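\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=2.5cm,right=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}

\title{Power-saving equidistribution of the roots of quartic congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1964 Hooley proved that the roots of an irreducible polynomial congruence of degree at least two are equidistributed as the modulus varies. His argument saves a small power of the logarithm in the Weyl sums. The results on prime moduli for quadratic polynomials rest on a saving of a power of the modulus. We prove such a power saving, unconditionally, for every irreducible quartic polynomial. The exponent is absolute, and the bound persists in arithmetic progressions and after twisting by Hecke characters. It follows that every limiting distribution of the roots to prime moduli has a bounded density.

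We show that the Weyl sum can be recovered from the divisors of the values of any sufficiently large family of binary norm forms, and that it cancels along each generic form whose discriminant has only small prime factors. These two steps work in every degree at least three. In degree four we construct the required forms by using a bilinear structure in the Pl\"ucker relation.
\end{abstract}

\section{Introduction}
Let $f\in\Z[t]$ be irreducible over $\Q$, of degree $d\ge 2$. We are interested in the solutions of
\[
f(\nu)\equiv 0 \pmod n,\qquad 0\le \nu<n,
\]
as $n$ grows. Listing the \emph{normalized roots} $\nu/n$ by increasing modulus gives a sequence in the unit interval. For $f=t^4-2$ it begins
\[
\frac01,\ \frac02,\ \frac27,\ \frac57,\ \frac2{14},\ \frac{12}{14},\ \frac8{23},\ \frac{15}{23},\ \dots
\]
Write $e(z)=e^{2\pi iz}$, and let $\rho_h(n)=\sum_\nu e(h\nu/n)$, the sum being over the roots modulo $n$. The number of roots is $\rho(n)=\rho_0(n)$, and $\sum_{n\le x}\rho(n)\sim c_fx$ with $c_f>0$. The equidistribution of the normalized roots is a consequence of the following bound.

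\begin{theorem}[Hooley \cite{H64}]
There is $c=c(d)>0$ such that, for each fixed $h\neq0$,
\[
\sum_{n\le x}\rho_h(n)\ll_{f,h} x(\log x)^{-c}.
\]
\end{theorem}

For $d=2$, Hooley \cite{H63} saved a power of $x$. Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{T} proved equidistribution to prime moduli. Musicantov and Zehavi \cite{MZ} showed for $t^2+1$ that it still holds when the corresponding Gaussian prime is confined to a sector. Each of these results on primes starts from a power saving for Weyl sums in arithmetic progressions.

For $d\ge3$, Hooley's argument and its extensions by Kowalski and Soundararajan \cite{KS} and Zehavi \cite{Z} draw their cancellation from the Chinese Remainder Theorem. This says nothing about prime moduli, which supply about $x/\log x$ of the roots, so the method cannot give a bound $o(x/\log x)$. In particular it is too weak to be used in a sieve; see the discussion in Welsh \cite{W}. Hooley \cite{H78} related the roots of $t^3+2$ to very short Kloosterman sums, for which he had to assume his Hypothesis $R^*$.

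Unconditional power savings are known over specially constructed sets of moduli, which is enough for the study of large prime factors of $f(n)$. This line of work began with Heath-Brown \cite{HB1} for $t^3+2$. It includes Ermoshin \cite{E} for cubics, Dartyge and Maynard \cite{DM} for cyclic and dihedral quartics, and the recent results of Hu \cite{Hu} and Lee \cite{L} in all degrees. As far as we know, no bound $o(x/\log x)$ for the sum over all moduli has appeared for any irreducible quartic.

\subsection{Our problem}
As in \cite{DFI,MZ}, we study the \emph{linear forms}
\[
\mathcal L_{h,q}(x)=\sum_{\substack{n\le x\\ q\mid n}}\rho_h(n).
\]

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $\delta>0$ such that, for every irreducible $f\in\Z[t]$ of degree four,
\[
\mathcal L_{h,q}(x)\ll_f x^{1-\delta}
\]
uniformly for $q\ge1$ and $1\le |h|\le x^{\delta}$.
\end{theorem}

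There is no condition on the Galois group of $f$. The saving is strong enough to be sieved, and to count divisors of $f(r)$ that are larger than $r$ by a power.

\begin{corollary}\label{cor}
There are absolute constants $c,C_0>0$ such that the following hold for every irreducible quartic $f$ and every interval $I\subseteq[0,1]$.
\begin{itemize}
\item[(a)] Uniformly in $q$ and $I$,
\[
\#\{(\nu,n): n\le x,\ q\mid n,\ \nu/n\in I\}=|I|\,\mathcal L_{0,q}(x)+O_f(x^{1-c}).
\]
\item[(b)] If $x\ge x_0(f)$ and $|I|\ge x^{-c}$, then
\[
\#\{(\nu,p): p\le x\text{ prime},\ \nu/p\in I\}\le C_0|I|\,\pi(x).
\]
\item[(c)] If $x\le y^{1+c}$, then
\[
\sum_{1\le r\le y}\#\{n\le x: n\mid f(r)\}=y\sum_{n\le x}\frac{\rho(n)}n+O_f(y^{1-c}).
\]
\end{itemize}
\end{corollary}

\textbf{Remark}: there are $(1+o(1))\pi(x)$ pairs $(\nu,p)$ with $p\le x$. So by (b), every weak limit of the distribution of the roots to prime moduli has density at most $C_0$. We do not prove that this density equals $1$.

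\subsection{The connection with ideals}
Let $K$ be a number field of degree $d$, with ring of integers $\OO$. An ideal $\fn$ of norm $n$ is \emph{cyclic} if $\OO/\fn\cong\Z/n\Z$. If $\gamma\in K$ is integral at the primes dividing $n$, then $\gamma$ is congruent modulo $\fn$ to a rational integer $\nu$, and we put
\[
e_\fn(\gamma)=e(\nu/n).
\]
Suppose $K=\Q(\theta)$ with $f(\theta)=0$. If $n$ is coprime to the discriminant and the leading coefficient of $f$, the relation $\nu\equiv\theta \pmod\fn$ is a bijection between the roots modulo $n$ and the cyclic ideals of norm $n$.

The sectors of \cite{MZ} are detected by Hecke characters, so we include these. A \emph{Hecke character modulo $m$} is a unitary character $\chi$ of the group of ideals coprime to $m$, such that $\chi((z))=\chi_\infty(z)$ whenever $z\equiv1 \pmod{m}$ in the multiplicative sense. Here $\chi_\infty$ is a continuous unitary character of $(K\otimes\R)^\times$. We call the norm of its differential at $1$ the \emph{frequency} of $\chi$.

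\subsection{Binary forms with friable discriminant}
Write $y_1,\dots,y_d$ for the conjugates of $y\in K$, and $|y|$ for the largest absolute value of its coordinates in a fixed basis. For $\alpha,\beta\in\OO$, the binary form $\Nm(u\alpha+v\beta)$ has discriminant
\[
D(\alpha,\beta)=\prod_{i<j}\omega_{ij}^2,\qquad \omega_{ij}=\alpha_i\beta_j-\alpha_j\beta_i .
\]
In this paper an integer is called \emph{$B$-friable} if it is nonzero and every prime \emph{power} dividing it is at most $B$.

\begin{definition}
The field $K$ has property $(F)$ if, for every $\eta>0$ and all large $Y$, there are at least $Y^{2d-\eta}$ pairs $\alpha,\beta\in\OO$ with $|\alpha|,|\beta|\le Y$ for which $D(\alpha,\beta)$ is $Y^\eta$-friable.
\end{definition}

The main theorem is deduced from the next two statements.

\begin{theorem}\label{thm:ideals}
For each $d\ge3$ there is $\delta=\delta(d)>0$ with the following property. If $K$ has degree $d$ and satisfies $(F)$, then
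\[
\sum_{\substack{\Nm\fn\le x,\ (\fn,m)=1\\ \fn\ \mathrm{cyclic}}}\chi(\fn)e_\fn(\gamma)\ll_K x^{1-\delta}.
\]
The bound is uniform over positive integers $m\le x^\delta$, elements $\gamma\in m^{-1}\OO\setminus\Q$ with $|\gamma|\le x^\delta$, and Hecke characters $\chi$ modulo $m$ of frequency at most $x^\delta$.
\end{theorem}

\begin{theorem}\label{thm:F}
Every quartic field has property $(F)$.
\end{theorem}

\textbf{Remark}: we expect $(F)$ to hold in every degree, but our construction does not extend to $d\ge5$.

\subsection{Rundown of the proof}
The approach of \cite{H78} and \cite{HB1} is to let a generator of $\fn$ move along a line $u\alpha+v\beta$, with $v$ fixed. The phase $e_\fn(\gamma)$ is then essentially periodic in $u$, but the period is far longer than the line. When the period factors into small pieces, Heath-Brown's $q$-analogue of van der Corput's method still gives cancellation. Only a small proportion of the lines have this property. Our main observation is that a small proportion already determines the sum over all ideals.

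In section~\ref{sec:planes} we prove that a bounded function on $\Z^d$ with no large Fourier coefficients on the major arcs has a small sum over almost every rank two lattice. This estimate is used twice.

In section~\ref{sec:overview} we reduce Theorem~\ref{thm:ideals} to three claims. Rather than generators of $\fn$, we use all multiples of $\fn$ of slightly larger norm. Every plane in our family contains the same proportion of these. For this reason we need only a lower bound for the number of planes, and nothing about their distribution. Section~\ref{sec:model} carries out this comparison, and section~\ref{sec:oneplane} obtains the cancellation on one plane.

In section~\ref{sec:roots} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor}.

In section~\ref{sec:construct} we prove Theorem~\ref{thm:F}. Planes in a quartic field are the points of a quadric in a sextic algebra. When a point is written as a product, the equation of the quadric becomes bilinear in two vectors of dimension three. An equation of this shape underlies Heath-Brown's work on $x^3+2y^3$ \cite{HB2}, whose method Lachand \cite{La} applied to friable values of binary cubic forms. Comparing a representation function with a truncated singular series is also a known device; compare Browning and Heath-Brown \cite{BHB}.

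\textbf{Conventions}: implied constants may depend on the field and on fixed parameters such as $\eta$ and $\epsilon$, where $\epsilon>0$ is arbitrarily small. A quantity is \emph{negligible} if it is smaller than every fixed negative power of the main parameter. We write $\|\vartheta\|$ for the distance from $\vartheta\in\R^d$ to $\Z^d$ in the maximum norm, and $\widehat a(\vartheta)=\sum_y a(y)e(-\vartheta\cdot y)$.

\section{Sums over planes}\label{sec:planes}
Given $X$ and $Q$, define the major arcs by
\[
\mathfrak M=\{\vartheta\in\R^d/\Z^d:\ \|q\vartheta\|\le Q/X\text{ for some }1\le q\le Q\}.
\]
Their measure is $O(Q^{d+1}X^{-d})$.

\begin{theorem}\label{thm:planes}
Let $2\le Q\le T$, $Y>8T^3$ and $X=TY$. Let $a:\Z^d\to\mathbb C$ be supported on $|y|\ll X$. Suppose that $|a|\le1$, and that $|\widehat a|\le X^dQ^{-d-1}$ on $\mathfrak M$. Then for every set $\mathcal U\subseteq\Z^2\cap[-T,T]^2$,
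\[
\sum_{|\alpha|,|\beta|\le Y}\Big|\sum_{(u,v)\in\mathcal U}a(u\alpha+v\beta)\Big|\ll Y^{2d}T^{2+\epsilon}Q^{-1/(d+2)}.
\]
\end{theorem}

\begin{proof}
Put $G=Q^{1/(d+2)}$. Only $O(T^2/G)$ elements of $\mathcal U$ are multiples of a primitive vector of size at most $T/G$. Their contribution is acceptable, and we remove them from $\mathcal U$.

Take a Fej\'er weight $W\ge0$ on $\Z^d$ with $W(\alpha)\ge1$ for $|\alpha|\le Y$, such that $\widehat W\ll Y^d$ and $\widehat W$ is supported on $\|\vartheta\|\le1/Y$. Set
\[
V=\sum_{\alpha,\beta}W(\alpha)W(\beta)\Big|\sum_{(u,v)\in\mathcal U}a(u\alpha+v\beta)\Big|^2.
\]
By Cauchy--Schwarz it suffices to show that $V\ll Y^{2d}T^{4+\epsilon}G^d/Q$. Expand the square, express $a$ through $\widehat a$, and sum over $\alpha$ and $\beta$. Using $2|\widehat a(\vartheta)\widehat a(\vartheta')|\le|\widehat a(\vartheta)|^2+|\widehat a(\vartheta')|^2$ and symmetry, we get
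\[
V\ll Y^{2d}\sum_{(u,v),(u',v')\in\mathcal U}\iint|\widehat a(\vartheta)|^2\,d\vartheta'\,d\vartheta,
\]
where the integral is over
\begin{equation}\label{eq:support}
\|u\vartheta-u'\vartheta'\|\le1/Y,\qquad \|v\vartheta-v'\vartheta'\|\le1/Y.
\end{equation}

Fix $\vartheta$, and write $(u',v')=g(u'',v'')$ with $u'',v''$ coprime. Two solutions $\vartheta'$ of \eqref{eq:support} differ by some $\zeta$ with $\|u''g\zeta\|,\|v''g\zeta\|\le2/Y$. B\'ezout's identity gives $\|g\zeta\|\le4T/Y<1/(2T)$. Hence $\|u''g\zeta\|=|u''|\,\|g\zeta\|$, and likewise for $v''$. Since $\max(|u''|,|v''|)>T/G$, it follows that $\|g\zeta\|\le2G/X$. Multiplication by $g$ preserves measure, so the solutions $\vartheta'$ have measure $O((G/X)^d)$.

The conditions \eqref{eq:support} also imply $\|\Delta\vartheta\|\le2T/Y$, where $\Delta=uv'-u'v$. Each value of $\Delta$ occurs $O(T^{2+\epsilon})$ times. Therefore
\begin{equation}\label{eq:V}
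V\ll Y^{2d}T^{2+\epsilon}(G/X)^d\int|\widehat a(\vartheta)|^2\,\mathcal N(\vartheta)\,d\vartheta,
\end{equation}
where $\mathcal N(\vartheta)$ counts the integers $|\Delta|\le2T^2$ with $\|\Delta\vartheta\|\le2T/Y$.

We next show that $\mathcal N(\vartheta)\ll T^2/Q$ for $\vartheta\notin\mathfrak M$. Lift $\vartheta$ to $\R^d$. Let $\Delta,\Delta'$ be nonzero integers counted by $\mathcal N(\vartheta)$, and let $\mathbf h,\mathbf h'$ be the integer vectors nearest to $\Delta\vartheta,\Delta'\vartheta$. Then $|\Delta'\mathbf h-\Delta\mathbf h'|\le8T^3/Y<1$. So all the fractions $\mathbf h/\Delta$ equal one reduced fraction $\mathbf b/q$, and $q\mid\Delta$. If $q>Q$ we are done. Otherwise $|q\vartheta-\mathbf b|>Q/X$. Together with $|\Delta/q|\,|q\vartheta-\mathbf b|\le2T/Y$, this gives $|\Delta/q|\le2T^2/Q$, as required.

By Parseval, the complement of $\mathfrak M$ contributes $O(T^2X^d/Q)$ to the integral in \eqref{eq:V}. By hypothesis, $\mathfrak M$ contributes $O(T^2X^dQ^{-d-1})$. This gives the required bound on $V$.
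\end{proof}

\section{Bounding the sum over ideals - An overview}\label{sec:overview}
We begin the proof of Theorem~\ref{thm:ideals}. Put $F(\fn)=\chi(\fn)e_\fn(\gamma)$ if $\fn$ is cyclic, coprime to $m$, and $x<\Nm\fn\le2x$. Put $F(\fn)=0$ otherwise. It suffices to prove that
\[
S:=\sum_\fn F(\fn)\ll x^{1-\delta}
\]
for large $x$. Indeed, summing over the dyadic ranges above $x^{1/2}$ then gives the theorem with $\delta/2$.

\subsection{The parameters}
Define $L$, and with it $T,Y,X,Q$, by
\[
T=(2L)^{4d+4},\qquad Y=T^4,\qquad X=TY,\qquad Q=L^\sigma,\qquad X^d=xQ^{3d}.
\]
The constant $0<\sigma\le1/(10d)$ is chosen at the end of this section, in terms of $d$ only. Given $\sigma$, we take $\eta$ and $\delta$ small enough that
\begin{equation}\label{eq:small}
Y^\eta\le Q^{1/(2d+4)},\qquad x^\delta\le Q .
\end{equation}
Let $\mathcal V$ be the set of integers
\[
v=v_0p_1\cdots p_{4d+3},\qquad 1\le v_0\le L<p_1<\dots<p_{4d+3}\le2L,
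\]
where the $p_i$ are prime. This representation is unique, $v\le T$, and $|\mathcal V|\gg Tx^{-\epsilon}$.

\subsection{Choosing the planes}
For $\alpha,\beta\in\OO$, let $\Omega\in\OO$ be the element with conjugates $\Omega_i=\prod_{j\ne i}\omega_{ij}$. Its norm is $\pm D(\alpha,\beta)$. Fix integral representatives of the ideal classes, and a $\Z$-basis of each.

\begin{claim}\label{cl:pairs}
There is a representative $\fa$ and a set $\mathcal G$ of $\gg Y^{2d-\eta}$ pairs $(\alpha,\beta)\in\fa^2$, with coordinates at most $Y$ in the basis of $\fa$, such that:
\begin{itemize}
\item[(1)] $\alpha\OO+\beta\OO=\fa$;
\item[(2)] $D(\alpha,\beta)$ is $Y^\eta$-friable;
\item[(3)] $|\omega_{ij}|\ge Y^{3/2}$ for all $i\ne j$;
\item[(4)] $\Tr(\gamma\alpha^{d-2}/\Omega)\ne0$.
\end{itemize}
\end{claim}

\begin{proof}
Apply $(F)$ with $\eta/10$ in place of $\eta$, and a small constant multiple of $Y$ in place of $Y$. An ideal $\fc$ has $O(Y^d/\Nm\fc)$ nonzero elements of size at most $Y$. Thus only $O(Y^{2d-\eta/5})$ of our pairs generate an ideal of norm above $Y^{\eta/5}$, and some single ideal $\fc$ is generated by $\gg Y^{2d-3\eta/10}$ of them.

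Let $\fa=z\fc$ be the representative of its class. After multiplying $z$ by a unit, all conjugates of $z$ are $O(1)$. Replace each pair by $(z\alpha,z\beta)$. This multiplies $D$ by $(\Nm\fa/\Nm\fc)^{2d-2}$, so (1) and (2) hold.

There are $O(Y^{d-1/4})$ elements $\alpha$ with a conjugate smaller than $Y^{3/4}$. For any other $\alpha$, the linear form $\beta\mapsto\omega_{ij}$ has a coefficient $\gg Y^{3/4}$. Hence (3) fails for $O(Y^{2d-1/4})$ pairs.

Finally, with $\xi=\beta/\alpha$,
\[
\Tr(\gamma\alpha^{d-2}/\Omega)=\frac1{\Nm\alpha}\sum_i\frac{\gamma_i}{\prod_{j\ne i}(\xi_j-\xi_i)}.
\]
This has a pole along $\xi_i=\xi_j$ whenever $\gamma_i\ne\gamma_j$, and such $i,j$ exist because $\gamma\notin\Q$. So $D$ times the trace is a nonzero polynomial of bounded degree in the coordinates of $\alpha$ and $\beta$. Thus (4) fails for $O(Y^{2d-1})$ pairs, uniformly in $\gamma$.
\end{proof}

\subsection{Reducing to three claims}
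Identify $\fa$ with $\Z^d$. For cyclic $\fn$ of norm $n$, the annihilator $(\fa\fn)^\perp\subset\R^d/\Z^d$ is a cyclic group of order $n$. Fix a smooth compactly supported function $b$ with $b(y)=1$ for $|y|\le2$. For $y\neq0$ define
\[
a(y)=\frac{b(y/X)}x\sum_{\fn:\ y\in\fa\fn}F(\fn)\Nm\fn=\frac{b(y/X)}x\sum_\fn F(\fn)\sum_{\vartheta\in(\fa\fn)^\perp}e(\vartheta\cdot y).
\]
Its \emph{model} $a^\sharp(y)$ is the last expression with $\vartheta$ restricted to elements of order at most $Q$. We set $a(0)=a^\sharp(0)=0$. For $(\alpha,\beta)\in\mathcal G$ write
\[
P(a)=\sum_{1\le u\le T}\sum_{v\in\mathcal V}a(u\alpha+v\beta),
\]
and define $P(a^\sharp)$ in the same way. The points in this sum are nonzero and satisfy $b(y/X)=1$.

\begin{claim}\label{cl:A}
$\displaystyle\sum_{(\alpha,\beta)\in\mathcal G}|P(a)-P(a^\sharp)|\ll x^\epsilon Y^{2d}T^2Q^{-1/(d+2)}$.
\end{claim}

\begin{claim}\label{cl:B}
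For each pair in $\mathcal G$, one has $P(a^\sharp)=\lfloor T\rfloor|\mathcal V|\big(S/x+O(Q^2/L)\big)$.
\end{claim}

\begin{claim}\label{cl:C}
For each pair in $\mathcal G$, one has $P(a)\ll T^2Q^{3d}L^{-c}$. Here $0<c\le1$ depends on $d$ but not on $\sigma$.
\end{claim}

Summing over $\mathcal G$ and using \eqref{eq:small}, the three claims give
\[
S/x\ll x^\epsilon\big(Q^{-1/(2d+4)}+Q^{3d}L^{-c}\big).
\]
Taking $\sigma=c/(10d)$, and then $\delta$ sufficiently small, proves Theorem~\ref{thm:ideals}.

\section{Replacing $a$ by its model}\label{sec:model}
In this section we prove Claims~\ref{cl:A} and \ref{cl:B}. We use only that $F$ is bounded and is supported on cyclic ideals with $x<\Nm\fn\le2x$.

The group $(\fa\fn)^\perp$ has elements of order $q$ only when $q\mid\Nm\fn$. These are the generators of $(\fa\fq)^\perp$, where $\fq=\fn+q\OO$ has norm $q$. A given $\fq$ divides $O(x/q)$ of the ideals $\fn$.

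\begin{proof}[Proof of Claim~\ref{cl:A}]
The divisor bound gives $a\ll x^\epsilon$. The sum of $e(\vartheta\cdot y)$ over the generators of $(\fa\fq)^\perp$ is a Ramanujan sum, of absolute value at most $\Nm(\fq+y\fa^{-1})$. So for $0<|y|\ll X$,
\[
a^\sharp(y)\ll\sum_{\Nm\fq\le Q}\frac{\Nm(\fq+y\fa^{-1})}{\Nm\fq}\ll x^\epsilon.
\]

Let $\vartheta\in\mathfrak M$, say $\|q\vartheta\|\le Q/X$ with $q\le Q$. Let $\vartheta_0\in(\fa\fn)^\perp$ have order greater than $Q$, so that $q\vartheta_0\neq0$. The trace form identifies the lattice dual to $\fa\fn$ with a fractional ideal of norm $\asymp1/x$. Its nonzero vectors therefore have length $\gg x^{-1/d}=Q^3/X$. Hence
\[
\|\vartheta_0-\vartheta\|\ge q^{-1}\big(\|q\vartheta_0\|-\|q\vartheta\|\big)\gg Q^2/X.
\]
By Poisson summation, $\sum_yb(y/X)e((\vartheta_0-\vartheta)\cdot y)$ is negligible. Only the omission of $y=0$ contributes appreciably, and we find
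\[
\widehat a(\vartheta)-\widehat{a^\sharp}(\vartheta)\ll x=X^dQ^{-3d}.
\]
Now apply Theorem~\ref{thm:planes} to $x^{-\epsilon}(a-a^\sharp)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:B}]
The frequency $\vartheta=0$ gives the main term. Let $\vartheta\in(\fa\fn)^\perp$ be nonzero, of order at most $Q$. As $\fn$ is cyclic, $\OO$ acts on $\fa/\fa\fn$ through $\Z$. By Claim~\ref{cl:pairs}(1), $\alpha$ and $\beta$ therefore generate $\fa/\fa\fn$ as a group. So $\vartheta\cdot\alpha$ and $\vartheta\cdot\beta$ do not both vanish in $\R/\Z$.

If $\vartheta\cdot\alpha\ne0$, the sum over $u$ is $O(Q)$. Otherwise $p_1\cdots p_{4d+3}\,\vartheta\cdot\beta\neq0$, because each $p_i$ exceeds $Q$, and the sum over $v_0$ is $O(Q)$. In both cases we gain a factor $Q/L$. The number of pairs $(\fn,\vartheta)$ is $\ll\sum_{\Nm\fq\le Q}x\ll xQ$, and the claim follows.
\end{proof}

\section{Bounding the sum $P(a)$}\label{sec:oneplane}
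We turn to Claim~\ref{cl:C}. Fix $(\alpha,\beta)\in\mathcal G$, and write $y=u\alpha+v\beta$ and $D=D(\alpha,\beta)$. Pass to the complementary divisor by writing $(y)=\fk\fn$. Then $\fk\subseteq\fa$ has norm $k\ll Q^{3d}$, and
\[
P(a)=\sum_\fk\sum_{v\in\mathcal V}\ \sum_{\substack{1\le u\le T\\ y\in\fk}}F(\fn)\frac{\Nm\fn}x,\qquad \fn=y\fk^{-1}.
\]
Fix $\fk$. By Claim~\ref{cl:pairs}(4), the integer
\[
B=mkD\,\Nm(\alpha)\Tr(mD\gamma\alpha^{d-2}/\Omega)
\]
is nonzero. Since $|B|\le L^{O(1)}$, it has $O(1)$ prime factors above $L$. Hence $p_1\mid B$ for only $O(T/L)$ values of $v$, and we bound their contribution trivially.

Fix any other $v$. The condition $xk<|\Nm y|\le2xk$ confines $u$ to $O(1)$ intervals, on each of which $\Nm y$ has a constant sign $\pm$. Claim~\ref{cl:C} reduces to showing that the sum over $u$ in one such interval $I_0\subseteq[1,T]$ is $O(TL^{-c})$.

\subsection{Factoring the phase}
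Put $\lambda=\alpha^{d-1}/(v^{d-1}\Omega)$, so that $v^{d-1}D\lambda\in\OO$. We have
\begin{equation}\label{eq:lagrange}
\sum_i\lambda_i\prod_{j\ne i}y_j=1,\qquad\text{that is,}\qquad \Tr(\lambda/y)=1/\Nm y.
\end{equation}
Indeed, after multiplication by $v^{d-1}$, both sides of the first identity are binary forms of degree $d-1$ in $u,v$. They agree on the $d$ distinct lines $y_i=0$, because $\alpha_iy_j-\alpha_jy_i=v\omega_{ij}$. Define
\[
\tau(u)=\pm k\Tr(\gamma\lambda/y)\in\Q,\qquad \mathcal R=(mk)^2v^{d-1}|D|.
\]

\begin{claim}\label{cl:factor}
For integers $u\in I_0$,
\[
F(\fn)=\chi_\infty(y)\,e(\tau(u))\,g_0(u)\prod_{p\mid\mathcal R}g_p(u),
\]
where the left side is read as $0$ if $y\notin\fk$. The functions $g_0,g_p$ are defined on $\Z$ and bounded by $1$. The function $g_0$ has period $mk$, and $g_p$ has period $p^{\ord_p\mathcal R}$.
\end{claim}

\begin{proof}
Let $g_0(u)=\chi(\fn)\overline{\chi_\infty(y)}$ if $\fn$ is integral and coprime to $m$, and $g_0(u)=0$ otherwise. Changing $u$ by a multiple of $mk$ preserves these conditions. When they hold, it multiplies $y$ by an element congruent to $1$ modulo $m$. So $g_0$ has period $mk$.

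For a prime $p$ let $\OO_p=\OO\otimes\Z_p$ and $\fn_p=y\fk^{-1}\OO_p$. We say that $u$ is \emph{admissible at $p$} in the following cases.
\begin{itemize}
\item $p\mid m$ and $\fn_p=\OO_p$. We then put $\nu_p=0$.
\item $p\nmid m$ and $\Z_p+\fn_p=\OO_p$. We then choose $\nu_p\in\Z_p$ with $\nu_p-\gamma\in\fn_p$.
\end{itemize}
Thus $\fn$ is integral, cyclic and coprime to $m$ exactly when $u$ is admissible at every prime.

Let $\psi_p$ be the standard character of $\Q_p/\Z_p$, so that $e(z)=\prod_p\psi_p(z)$ for $z\in\Q$. Put $g_p(u)=0$ if $u$ is not admissible at $p$. Otherwise put
\[
g_p(u)=\psi_p\Big(\pm\frac{k\nu_p}{\Nm y}-\tau(u)\Big)=\psi_p\big(\pm\Tr(\lambda\kappa_p)\big),\qquad \kappa_p=\frac{k(\nu_p-\gamma)}y .
\]
The two expressions agree by \eqref{eq:lagrange}, and the first does not depend on the choice of $\nu_p$. If $u\in I_0$ is admissible everywhere, the first expression gives $\prod_pg_p(u)=e_\fn(\gamma)e(-\tau(u))$. Note that $\kappa_p\in\OO_p$ when $p\nmid m$, since $k\in\fk$.

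\textbf{For $p\nmid\mathcal R$}: here $\lambda$ is integral at $p$. For $z\in\OO$, the rational number $\sum_iz_i\lambda_i\prod_{j\ne i}y_j$ is then $p$-integral. By \eqref{eq:lagrange}, its difference from $z_1$ is $\sum_{i\ne1}(z_i-z_1)\lambda_i\prod_{j\ne i}y_j$, which is a $p$-integral multiple of $y_1$. So every $u$ is admissible at $p$, and the second expression gives $g_p=1$.

\textbf{For $p\mid\mathcal R$}: let $j=\ord_p(v^{d-1}D)$, so that $g_p(u)$ depends only on $\kappa_p$ modulo $p^j\OO_p$. Suppose $u'\equiv u\pmod{p^{\ord_p\mathcal R}}$, and mark the corresponding objects with a prime. Then
\[
y'-y\in pk\OO_p\cap p^jmk\OO_p .
\]
In particular $\fn_p'+p\OO_p=\fn_p+p\OO_p$. By Nakayama's lemma, $u'$ is admissible if and only if $u$ is. Assume that both are.

If $p\mid m$, then $y/y'\in1+p^jm\OO_p$, and so $\kappa_p'-\kappa_p=(k/y)\gamma(1-y/y')\in p^j\OO_p$.

If $p\nmid m$, then $(\nu_p-\gamma)(y'-y)/y=\kappa_p(y'-y)/k$ lies in $p^j\OO_p$. Write it as $p^j(z+z')$ with $z\in\Z_p$ and $z'\in\fn_p'$. Then
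\[
\nu_p+p^jz-\gamma=(\nu_p-\gamma)y'/y-p^jz'\in\fn_p'.
\]
We may therefore take $\nu_p'=\nu_p+p^jz$, which gives $\kappa'_p-\kappa_p=-p^jkz'/y'\in p^j\OO_p$. In both cases $g_p(u')=g_p(u)$.
\end{proof}

\subsection{The oscillating factor}
We need to compute only one of the local factors. From now on $p=p_1$, so that $p\parallel v$ and $p\nmid B$.

\begin{claim}\label{cl:osc}
The function $g_p$ vanishes on multiples of $p$. There is $c_p\not\equiv0\pmod p$ such that, for $p\nmid u$ and $t\in\Z$,
\[
g_p(u+p^{d-2}t)=g_p(u)\,e(c_pt\bar u^2/p),
\]
where $\bar u$ is the inverse of $u$ modulo $p$.
\end{claim}

\begin{proof}
If $p\mid u$ then $\fn_p\subseteq p\OO_p$, so $u$ is not admissible. Otherwise $y\equiv u\alpha$ is a unit of $\OO_p$. We may then take $\nu_p=0$, and $g_p(u)=\psi_p(-\tau(u))$. The Taylor coefficients of $-p^{d-1}\tau$ at $u$ lie in $\Z_p$. Its first derivative is
\[
\pm k(p/v)^{d-1}\Tr\Big(\frac{\gamma\alpha^d}{\Omega y^2}\Big)\equiv \pm k(p/v)^{d-1}\Tr\Big(\frac{\gamma\alpha^{d-2}}{\Omega}\Big)\bar u^2\pmod p .
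\]
The coefficient of $\bar u^2$ is a unit because $p\nmid B$. The higher terms do not contribute, since $2(d-2)\ge d-1$.
\end{proof}

\subsection{Removing the other factors}
The next claim is a form of the $q$-analogue of van der Corput's method; compare \cite{HB1}.

\begin{claim}\label{cl:vdc}
Let $r\ge1$, and let $f_1,\dots,f_r:\Z\to\mathbb C$ be bounded by $1$. Suppose $f_i$ has period $q_i\le H$, with $p\nmid q_i$. Then for every interval $I$,
\[
\sum_{u\in I}g_p(u)f_1(u)\cdots f_r(u)\ll_r|I|\,p^{-2^{-r}}+p^{d-1}+pH.
\]
\end{claim}

\begin{proof}
Replace $u$ by $u+p^{d-2}t+\sum_iq_ij_i$, and average over $t,j_1,\dots,j_r\in\{1,\dots,p\}$. This changes the sum by $O_r(p^{d-1}+pH)$. Let $E(u)$ be the average for a fixed $u$.

The factor $f_i$ does not depend on $j_i$. For each fixed $t$, we can therefore remove $f_1,\dots,f_r$ by $r$ applications of Cauchy--Schwarz, the $i$th of which doubles the variable $j_i$. Together with H\"older's inequality in $t$, this gives
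\[
|E(u)|^{2^r}\le\mathop{\mathbb E}_{j_i,j_i'}\ \mathop{\mathbb E}_t\prod_{A\subseteq\{1,\dots,r\}}\mathcal C^{|A|}g_p(w+h_A+p^{d-2}t).
\]
Here $\mathbb E$ denotes an average, $\mathcal C$ is complex conjugation, $w=u+\sum_iq_ij_i$, and $h_A=\sum_{i\in A}h_i$ with $h_i=q_i(j_i'-j_i)$. By Claim~\ref{cl:osc}, the average over $t$ vanishes unless no $w+h_A$ is divisible by $p$ and
\[
\sum_A(-1)^{|A|}(w+h_A)^{-2}\equiv0\pmod p.
\]
The vector $(w,h_1,\dots,h_r)$ is uniformly distributed modulo $p$. Outside a proportion $O_r(1/p)$ of cases, the $h_A$ are distinct modulo $p$. The left side is then a nonzero rational function of $w$, with $O_r(1)$ zeros. Hence $|E(u)|^{2^r}\ll_r1/p$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:C}]
On $I_0$ we have $|\Nm y|>x$, so every conjugate satisfies $|y_i|\gg XQ^{-3d}$. By Claim~\ref{cl:pairs}(3) we have $\lambda_i\ll1$. Hence $\tau(u)\ll Q^{6d+1}/X\ll1/L$.

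Cut $I_0$ into $O(T^{1/4})$ intervals of length at most $T^{3/4}$. On each of them, every $y_i$ is constant up to a factor $1+O(Q^{3d}T^{-1/4})$. So $\chi_\infty(y)e(\tau(u))|\Nm y|/(kx)$ is constant up to $O(1/L)$.

By Claim~\ref{cl:pairs}(2) and \eqref{eq:small}, each prime power dividing $\mathcal R$ is at most $(mk)^2(2L)^{d-1}Y^\eta\le L^d$. Also $\mathcal R\le L^{O_d(1)}$. We may therefore collect $g_0$ and the local factors other than $g_p$ into $r=O_d(1)$ groups, each with a period that is at most $H=L^{2d}$ and coprime to $p$. By Claims~\ref{cl:factor} and \ref{cl:vdc}, the sum over $I_0$ is
\[
\ll TL^{-2^{-r}}+T^{1/4}L^{2d+1}+T/L\ll TL^{-2^{-r}}.
\]
The bound on $r$ does not depend on $\sigma$. Summing over $v$ and $\fk$ proves the claim.
\end{proof}

This completes the proof of Theorem~\ref{thm:ideals}.

\section{From ideals to roots}\label{sec:roots}
Let $f$ be an irreducible quartic with a root $\theta$, and let $K=\Q(\theta)$. We use Theorem~\ref{thm:F}, which is proved in the next section, and the classical bounds $\rho(n)\ll n^\epsilon$ and $\sum_{n\le x}\rho(n)\ll x$.

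\subsection{Linear forms}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta_1\le1/2$ be admissible in Theorem~\ref{thm:ideals} for $d=4$, and put $\delta=\delta_1/10$. We may assume $q\le x$. Let $\Delta_f$ be the absolute value of the product of the discriminant and the leading coefficient of $f$.

Write $n=n_0n_1$, where $n_0$ is composed of primes dividing $q\Delta_f$, and $(n_1,q\Delta_f)=1$. The condition $q\mid n$ becomes $q\mid n_0$. The terms with $n_0>x^{\delta_1/4}$ contribute
\[
\ll x\sum_{n_0>x^{\delta_1/4}}\frac{\rho(n_0)}{n_0}\ll x^{1-\delta_1/8}\prod_{p\mid q\Delta_f}(1-p^{-1/3})^{-1}\ll x^{1-\delta}.
\]

For the other terms, fix $n_0$ and a root $\nu_0$ modulo $n_0$. The roots $\nu_1$ modulo $n_1$ correspond to the cyclic ideals $\fn$ coprime to $m=n_0\Delta_f$. If $\nu$ is the root modulo $n$ determined by $\nu_0$ and $\nu_1$, then
\[
e(h\nu/n)=e(h\nu_0\bar n_1/n_0)\,e_\fn(h\theta/n_0).
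\]
Expand the first factor in Dirichlet characters modulo $n_0$. The coefficients have absolute value at most $1$. Each character, composed with the norm, is a Hecke character modulo $m$ of frequency $0$. By Theorem~\ref{thm:ideals} with $\gamma=h\theta/n_0$, these terms contribute
\[
\ll\sum_{n_0\le x^{\delta_1/4}}\rho(n_0)\,n_0\,(x/n_0)^{1-\delta_1}\ll x^{1-\delta_1/2}.\qedhere
\]
\end{proof}

\subsection{Prime moduli and large divisors}
\begin{proof}[Proof of Corollary~\ref{cor}]
Take $c=\delta/10$. Theorem~\ref{thm:main} and the Erd\H os--Tur\'an inequality give (a), with the stronger error term $O(x^{1-\delta/2})$.

For (b), let $q$ be squarefree. Comparing Euler products gives $\sum_{q\mid n}\rho(n)n^{-s}=\zeta_K(s)\sum_nh_q(n)n^{-s}$, with $\sum_n|h_q(n)|n^{-3/4}\ll q^\epsilon$. The number of ideals of norm at most $x$ is a constant multiple of $x$, up to $O(x^{3/4})$. Therefore
\[
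\mathcal L_{0,q}(x)=c_fx\prod_{p\mid q}g(p)+O(q^\epsilon x^{3/4}),\qquad \frac{g(p)}{1-g(p)}=\sum_{j\ge1}\frac{\rho(p^j)}{p^j}.
\]
Apply Selberg's upper bound sieve \cite[Chapter 7]{FI} to the moduli of the pairs $(\nu,n)$ with $\nu/n\in I$, using weights supported up to $z=x^{\delta/10}$. By (a), the count in (b) is at most
\[
\frac{c_f|I|x}{G(z)}+O(z^2x^{1-\delta/2}),\qquad G(z)=\sum_{\substack{q\le z\\ q\text{ squarefree}}}\prod_{p\mid q}\frac{g(p)}{1-g(p)}\ge\sum_{n\le z}\frac{\rho(n)}n\sim c_f\log z .
\]
This proves (b) with $C_0=11/\delta$.

For (c), put $B_1(t)=t-\lfloor t\rfloor-1/2$. The error term is
\[
\sum_{n\le x}\sum_\nu\Big(B_1\Big(\frac{-\nu}n\Big)-B_1\Big(\frac{y-\nu}n\Big)\Big).
\]
The moduli $n\le y^{1-c}$ contribute $O(y^{1-c})$. For the larger moduli and $1\le h\le y^{2c}$, partial summation bounds the $h$th Weyl sum of either family of points by $O(hy^cx^{1-\delta})$. The inequalities of Erd\H os--Tur\'an and Koksma now give $O(xy^{-2c}+y^{3c}x^{1-\delta})=O(y^{1-c})$.
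\end{proof}

\section{Constructing forms with friable discriminant}\label{sec:construct}
It remains to prove Theorem~\ref{thm:F}. Throughout, $K=\Q(\theta)$ is quartic and $\theta\in\OO$.

\subsection{The Pl\"ucker quadric}
The absolute Galois group of $\Q$ permutes the indices $1,\dots,4$. Let $E$ be the algebra of Galois-equivariant families $\mu=(\mu_{ij})$ of algebraic numbers, indexed by the six unordered pairs. Let $C$ be the subalgebra on which complementary pairs have equal entries. These are \'etale $\Q$-algebras of degrees $6$ and $3$, and they need not be fields. Let $\OO_E$ and $\OO_C$ be their maximal orders. The relative norm $\nr:E\to C$ is
\[
\nr(\mu)=(\mu_{12}\mu_{34},\ \mu_{13}\mu_{24},\ \mu_{14}\mu_{23}).
\]

The map $\alpha\wedge\beta\mapsto(\omega_{ij})$ identifies $\bigwedge^2_\Q K$ with the alternating equivariant families. For a suitable positive integer $A$, the formula
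\[
\omega_{ij}(\mu)=A\,\mu_{ij}(\theta_j-\theta_i)
\]
therefore embeds $\OO_E$ in $\bigwedge^2_\Z\OO$. An element of $\bigwedge^2_\Z\OO$ has the form $\alpha\wedge\beta$ exactly when
\[
\omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}=0.
\]
For $\omega=\omega(\mu)$, the left side is a linear form in $\nr(\mu)$ with three nonzero coefficients. It becomes rational on division by $\prod_{i<j}(\theta_j-\theta_i)$. Rescale it to a surjection $\ell:\OO_C\to\Z$. The relation then reads $\ell(\nr\mu)=0$.

The pairing $\ell(zw)$ on $C$ and the quadratic form $\ell(\nr\mu)$ on $E$ are both nondegenerate. Also $\ell(1)=0$, because $\omega(1)=A\wedge\theta$. Theorem~\ref{thm:F} reduces to the following.

\begin{claim}\label{cl:quadric}
For every $\eta>0$ and all large $Z$, there are at least $Z^{4-\eta}$ elements $\mu\in\OO_E$ with $|\mu|\ll Z$ and $\ell(\nr\mu)=0$, such that $\Nm\mu$ is $Z^\eta$-friable.
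\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:F}, given the claim]
Write $\omega(\mu)=\alpha\wedge\beta$, where $\alpha,\beta$ is a reduced basis of a rank two lattice and $\alpha$ is the shorter vector. Then $|\alpha||\beta|\ll Z$, the pair determines $\mu$, and
\[
D(\alpha,\beta)=A^{12}\operatorname{disc}(\theta)(\Nm\mu)^2 .
\]
Given $\alpha$, the component of $\beta$ along $\alpha$ is $O(|\alpha|)$ and its three other components are $O(Z/|\alpha|)$. This leaves $O(Z^3/|\alpha|^2)$ choices of $\beta$. So only $O(Z^{4-2\eta})$ of the pairs have $|\alpha|\le Z^{1/2-\eta}$.

The remaining $\gg Z^{4-\eta}$ pairs have $|\alpha|,|\beta|\ll Z^{1/2+\eta}$, and their discriminants are $O(Z^{2\eta})$-friable. Since $\eta$ is arbitrary, $(F)$ follows.
\end{proof}

\subsection{The bilinear equation}
Fix a large integer $J\ge4$, and write
\[
Z=M^{3J+1},\qquad H_1=M^{2J+2},\qquad H_2=M^{4J},\qquad\text{so that}\quad H_1H_2=Z^2.
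\]
We look for solutions $\mu=\mu_0\mu_1\mu_2$. Here $\mu_0$ is a free variable of size $M$, while $\mu_1$ and $\mu_2$ are products of $J$ and $2J$ elements of size $M$. The equation becomes
\[
\ell(zw)=0,\qquad z=\nr(\mu_0\mu_1),\quad w=\nr(\mu_2).
\]
We use repeatedly that an element of $\OO_E$ of nonzero norm and size $M^{O(1)}$ has $O(M^\epsilon)$ divisors of size $M^{O(1)}$. The letters $Q,T,Y,X,a,a^\sharp$ are given new values below.

\subsubsection{The factors}
Normalize Lebesgue measure so that $\OO_E$ and $\OO_C\cong\Z^3$ have covolume one. Fix a smooth function $\phi\ge0$, compactly supported in $(E\otimes\R)^\times$, with $\phi(1)>0$. The norm is a submersion there. So it pushes $\phi(\mu)\,d\mu$ forward to $\Phi(z)\,dz$, with $\Phi\ge0$ smooth and compactly supported, and $\Phi(1)>0$. Since $\ell(1)=0$, there is a bounded neighbourhood $U$ of $1$ in $C\otimes\R$ such that
\begin{equation}\label{eq:integral}
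\int_{\ell(zw)=0}\Phi(z)\,dz\gg1\qquad(w\in U),
\end{equation}
the integral being with respect to area.

Let $Q=M^{c_0}$, with $0<c_0\le1/10$ small and fixed. Let $\mathcal P$ be the set of $\mu\in\OO_E$ such that $\mu/M$ lies in a small fixed box about $1$, and $\Nm\mu$ has no prime factor up to $Q$. The norm form has no fixed prime divisor, so the fundamental lemma of the sieve \cite[Chapter 6]{FI} gives $|\mathcal P|\gg M^6(\log M)^{-6}$.

Let $\mathcal M_j$ be the set of products of $j$ elements of $\mathcal P$ with pairwise coprime norms. Each of these norms has $O(1)$ prime factors. A given prime $p>Q$ divides the norm of $O(M^6/Q)$ elements of $\mathcal P$. Hence almost all $j$-tuples have pairwise coprime norms, and $|\mathcal M_j|\gg M^{6j-\epsilon}$. We take the box small enough that $\nr(\mu_2)/H_2\in U$ for all $\mu_2\in\mathcal M_{2J}$.

\subsubsection{The planes}
There are $\gg H_2^3M^{-\epsilon}$ distinct values $w=\nr(\mu_2)$ with $\mu_2\in\mathcal M_{2J}$. Each defines a lattice $\Pi_w=\{z\in\OO_C:\ell(zw)=0\}$. Put $R=Q^{1/100}$. We discard two kinds of $w$.
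\begin{itemize}
\item Those for which $z\mapsto\ell(zw)$ vanishes identically modulo some prime $p$. Necessarily $p>Q$, since $w$ is a unit at the smaller primes. For large $M$ the pairing is nondegenerate modulo $p$, so $w\in p\OO_C$. There are $O(H_2^3/Q^2)$ such $w$.
\item Those for which $\Pi_w$ contains a primitive vector $z$ with $|z|\le H_2^{1/2}/R$. A given $z$ confines $w$ to a rank two lattice of covolume $\asymp|z|$, which leaves $O(H_2^2/|z|)$ choices. There are $O(H_2^3/R^2)$ such $w$.
\end{itemize}
The remaining set $\mathcal W$ still has $\gg H_2^3M^{-\epsilon}$ elements. For $w\in\mathcal W$, the lattice $\Pi_w$ has covolume $\asymp H_2$ and determines $w$ up to sign.

Let $C_1$ be a large constant, and put
\[
Y=C_1RM^{2J},\qquad T=C_1RM^2,\qquad X=TY\asymp R^2H_1 .
\]
A reduced basis of $\Pi_w$ has both vectors of size between $H_2^{1/2}/R$ and $Y$. In this basis, every $z\in\Pi_w$ with $z/H_1\in\operatorname{supp}\Phi$ has coordinates at most $T$. For large $M$ we have $Q\le T$ and $Y>8T^3$.

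\subsubsection{The counting function and its model}
Define
\[
a(z)=\sum_{\mu_1\in\mathcal M_J}\ \sum_{\substack{\mu_0\in\OO_E\\ \nr(\mu_0\mu_1)=z}}\phi\big(\mu_0\mu_1/H_1^{1/2}\big).
\]
For $\vartheta\in\R^3/\Z^3$ of order $q$, put $G(\vartheta)=q^{-6}\sum_{\mu\bmod q}e(-\vartheta\cdot\nr\mu)$. The model of $a$ is
\[
a^\sharp(z)=\Sigma\,\Phi(z/H_1)\sum_{q\le Q}A_q(z),\qquad A_q(z)=\sum_{\vartheta\text{ of order }q}G(\vartheta)e(\vartheta\cdot z),
\]
where $\Sigma=\sum_{\mu_1\in\mathcal M_J}|\Nm\mu_1|^{-1}$. Note that $M^{-\epsilon}\ll\Sigma\ll1$.

\subsection{Analyzing the model}
We need three facts about $a^\sharp$.

\begin{claim}\label{cl:bounded}
One has $a\ll M^\epsilon$ and $a^\sharp\ll M^\epsilon$.
\end{claim}

\begin{proof}
The first bound is the divisor bound. For the second we may assume $\Nm z\ne0$. The function $q\mapsto A_q(z)$ is multiplicative, so we work at one prime $p$. Write $s(z)=\ord_p\Nm z$.

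Let $\varrho$ be the density on $\OO_{C,p}$ of the image under $\nr$ of the Haar probability measure on $\OO_{E,p}$. It is invariant under the open group $U_p=\nr(\OO_{E,p}^\times)$. This group equals $\OO_{C,p}^\times$ for all but finitely many $p$. The preimage of $zU_p$ consists of at most $(s(z)+1)^3$ orbits of $\OO_{E,p}^\times$, each of measure $p^{-s(z)}\operatorname{vol}(\OO_{E,p}^\times)$. The set $zU_p$ has measure $p^{-s(z)}\operatorname{vol}(U_p)$. Hence
\[
\varrho(z)\ll(s(z)+1)^3 .
\]
If $s(z)=0$ and $U_p=\OO_{C,p}^\times$, the same computation gives $\varrho(z)=1+O(1/p)$.

By orthogonality, $\sum_{i\le j}A_{p^i}(z)$ is the mean of $\varrho$ over $z+p^j\OO_{C,p}$. This mean is $O((j+1)^3)$, since the proportion of the coset on which $s\ge3j+i$ decays geometrically in $i$. It equals $\varrho(z)$ as soon as $j>s(z)$ and $1+p^{j-s(z)}\OO_{C,p}\subseteq U_p$.

It follows that $\sum_{j\ge0}|A_{p^j}(z)|\ll(s(z)+2)^4$ for every $p$. For all but finitely many $p$, the sum is $1+O(1/p)$ whenever $p\nmid\Nm z$. Taking the product over $p\le Q$ gives $\sum_{q\le Q}|A_q(z)|\ll M^\epsilon$.
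\end{proof}

\begin{claim}\label{cl:major}
The difference $\widehat a-\widehat{a^\sharp}$ is negligible on $\mathfrak M$.
\end{claim}

\begin{proof}
Write a point of $\mathfrak M$ as $\vartheta+t$, with $\vartheta$ of order $q\le Q$ and $|t|\le Q/H_1$. Fix $\mu_1$. As a function of $\mu_0$, the weight
\[
\phi(\mu_0\mu_1/H_1^{1/2})\,e(-t\cdot\nr(\mu_0\mu_1))
\]
has $j$th derivatives $O((Q/M)^j)$. Apply Poisson summation in each residue class modulo $q$. Since $Q^2\le M^{1/5}$, the nonzero frequencies are negligible. As $\mu_1$ is a unit modulo $q$, the mean of $e(-\vartheta\cdot\nr(\mu_0\mu_1))$ over the classes is $G(\vartheta)$. Summing over $\mu_1$ gives
\[
\widehat a(\vartheta+t)=\Sigma\,G(\vartheta)H_1^3\int\Phi(z)e(-H_1t\cdot z)\,dz
\]
up to a negligible error. Poisson summation in $z$ gives the same formula for $\widehat{a^\sharp}$, because distinct points of order at most $Q$ are at least $Q^{-2}$ apart.
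\end{proof}

\begin{claim}\label{cl:mainterm}
For $w\in\mathcal W$, one has $\sum_{z\in\Pi_w}a^\sharp(z)\gg M^{-\epsilon}H_1^2/H_2$.
\end{claim}

\begin{proof}
In the reduced basis of $\Pi_w$, the function $\Phi(z/H_1)$ has $j$th derivatives $O((R/M^2)^j)$. By Poisson summation, a point $\vartheta$ of order $q\le Q$ contributes negligibly unless it annihilates $\Pi_w$. Since $z\mapsto\ell(zw)$ maps $\OO_C$ onto $\Z$, those which do are given by $\vartheta\cdot z=b\,\ell(zw)/q$ with $(b,q)=1$.

Now $w=\nr(\mu_2)$, and $\mu_2$ is a unit modulo $q$. The substitution $\mu\mapsto\mu\mu_2^{-1}$ removes $w$ from $G(\vartheta)$. Up to a negligible error, the sum in the claim is therefore
\[
\Sigma\,\mathfrak S(Q)\,\frac{H_1^2}{\operatorname{covol}\Pi_w}\int_{\ell(zw)=0}\Phi(z)\,dz,\qquad
\mathfrak S(Q)=\sum_{q\le Q}\ \sum_{\substack{b\bmod q\\ (b,q)=1}}q^{-6}\sum_{\mu\bmod q}e\Big(\frac{-b\,\ell(\nr\mu)}q\Big).
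\]
Here $\mathfrak S(Q)$ is the truncated singular series of a fixed nondegenerate quadratic form in six variables. Its $q$th term is $O(q^{-2})$, so it converges to the product of the local densities. Each density is positive, because $\mu=1$ is a nonsingular zero. Thus $\mathfrak S(Q)\gg1$ for large $M$, and \eqref{eq:integral} finishes the proof.
\end{proof}

\subsection{Counting the solutions}
\begin{proof}[Proof of Claim~\ref{cl:quadric}]
By Claims~\ref{cl:bounded} and \ref{cl:major}, Theorem~\ref{thm:planes} applies in dimension three to $M^{-\epsilon}(a-a^\sharp)$. Take $\mathcal U=\Z^2\cap[-T,T]^2$, and keep only the reduced bases of the lattices $\Pi_w$. We obtain
\[
\sum_{w\in\mathcal W}\Big|\sum_{z\in\Pi_w}\big(a(z)-a^\sharp(z)\big)\Big|\ll M^\epsilon Y^6T^2Q^{-1/5}\ll M^\epsilon R^8Z^4Q^{-1/5}\ll Z^4Q^{-1/10}.
\]
By Claim~\ref{cl:mainterm}, the model contributes $\gg M^{-\epsilon}H_1^2H_2^2=M^{-\epsilon}Z^4$ in total. Hence
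\[
\sum_{w\in\mathcal W}\sum_{z\in\Pi_w}a(z)\gg M^{-\epsilon}Z^4 .
\]
Choose one $\mu_2$ for each $w$. We have found $\gg M^{-\epsilon}Z^4$ triples $(\mu_0,\mu_1,\mu_2)$ whose product $\mu$ satisfies $\ell(\nr\mu)=0$, $\Nm\mu\neq0$ and $|\mu|\ll Z$. Each $\mu$ arises from $O(M^\epsilon)$ triples.

The factors of $\mu_1$ have pairwise coprime norms of size $O(M^6)$, as do those of $\mu_2$. Also $\Nm\mu_0\ll M^6$. So every prime power dividing $\Nm\mu$ is $O(M^{18})$. This is at most $Z^\eta$ once $J$ is large enough, which proves the claim and with it Theorem~\ref{thm:F}.
\end{proof}

\end{document}
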